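\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\title{Four-manifolds with total $Q$-curvature\\ at least that of $S^2\times S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\pfend}{\hfill $\Box$ \medskip}
\newcommand{\real}{\mathbb{R}}
\newcommand{\cp}{\mathbb{CP}^2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\la}{\langle} \newcommand{\ra}{\rangle}
\newcommand{\cg}{{\cal G}} \newcommand{\cq}{{\cal Q}} \newcommand{\rr}{{\cal R}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\maketitle

\begin{abstract}
We classify the four-manifolds of positive Yamabe constant whose total
$Q$-curvature is at least that of $S^2\times S^2$. In particular,
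$S^2\times S^2$ has the third largest volume among all Einstein
four-manifolds with $\ric=3g$, and it is determined by its volume.
\end{abstract}

\section{Introduction} \label{intro}

The simply connected symmetric Einstein four-manifolds with $\ric=3g$ are
$S^4$, $\cp$ and $S^2\times S^2$. Their volumes are $8\pi^2/3$, $2\pi^2$ and
$16\pi^2/9$, in the ratio $1:\frac34:\frac23$. Bishop's inequality puts the
sphere first among all Einstein four-manifolds with this normalisation, and
one would like to know how the list continues. Honda and Mondino \cite{HM}
ask for its second entry. Li, Miao and Zhang \cite{LMZ}, who treat the
K\"ahler analogue, expect $\cp$ to come second in real dimension four.

The published gap theorems known to us either are not explicit \cite{HM},
or fix the topology \cite{G3,AES}, or involve a further invariant \cite{GM}.
The main difficulty is that the second Betti number is not given in advance;
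indeed, infinitely many four-manifolds carry positive Einstein metrics
\cite{Oz}. Here we determine the list down to and including
$S^2\times S^2$, as a consequence of a theorem in conformal geometry.

Throughout, $(M,g)$ is a closed connected Riemannian four-manifold with
scalar curvature $s$ and trace-free Ricci tensor $E$. We write $Y$ for the
Yamabe constant of its conformal class, and
$$ \kappa=\int_M\left(\frac{s^2}{24}-\frac{|E|^2}{2}\right) $$
for its {\em total $Q$-curvature}, which is conformally invariant. If
$\ric=3g$, then $Y>0$ and $\kappa=6\vol(M)$. Thus $\kappa=32\pi^2/3$ for the
standard $S^2\times S^2$, that is, the product of two round spheres of equal
radius.

The paper is organised as follows. Section \ref{prelim} fixes conventions.
Our method is to take all self-dual harmonic forms at once, and to use their
pointwise Gram matrix as the source of an elliptic equation for a
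matrix-valued conformal factor. This equation is solved in section
\ref{matrix}. In section \ref{bochner} its solution serves as a weight in two
Bochner identities, which are combined in section \ref{weyl} to give:

\begin{thm} \label{weylthm}
If $M$ is oriented, $Y>0$ and $b_+\geq2$, then
$$ \int_M|W^+|^2 \ > \ \frac{3b_++1}{4}\,\kappa . $$
\end{thm}

This should be compared with Gursky's inequality \cite{G1}, which can be
written as $\int|W^+|^2\geq\kappa$ whenever $Y>0$ and $b_+\geq1$. Gursky,
Kelleher and Streets \cite{GKS} obtained a lower bound for $\int|W^+|^2$ that
grows linearly with $b_+$, from an estimate of Cwikel--Lieb--Rozenblum type.
For our purposes the value of the slope is decisive: it has to exceed
$\frac12$ to improve on Bishop's bound for large $b_+$, and it has to reach
$\frac34$ to detect $S^2\times S^2$.

Section \ref{class} deduces our main result:

\begin{thm} \label{mainthm}
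Suppose that $Y>0$ and $\kappa\geq32\pi^2/3$. Then one of the following holds:
\begin{itemize}
\item $M$ is diffeomorphic to $S^4$;
\item $M$ is homeomorphic to $\cp$;
\item $\kappa=32\pi^2/3$, and $(M,g)$ is conformal to the standard $S^2\times S^2$.
\end{itemize}
Moreover, if $\ric=3g$ and $\vol(M)\geq\frac23\vol(S^4)$, then $(M,g)$ is
isometric to the round $S^4$, to $\cp$ with the Fubini--Study metric, or to
the standard $S^2\times S^2$.
\end{thm}

Nothing is assumed about the topology, the Weyl energy or the sectional
curvature. The closest earlier statements, due to Chang, Gursky and Yang
\cite{CGY2} and to Chang, Gursky and Zhang \cite{CGZ}, assume a bound on the
ratio $\int|W|^2/\kappa$, which limits the Euler characteristic from the
outset. We use their results once theorem \ref{weylthm} has reduced the
problem to $b_2\leq2$.

%-------------------------------------------------------------------

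\section{Conformal invariants and self-dual forms} \label{prelim}

Until section \ref{class}, $M$ is oriented and $Y>0$. All statements to be
proved there are conformally invariant, so we take $g$ to be a Yamabe
minimiser \cite{LP}. Then $\sigma=s/6$ is a positive constant. We write
$\|\cdot\|$ for the $L^2$-norm and $\Delta=\dv\nabla$, and we identify vectors
with 1-forms. Greek indices refer to normal coordinates centred at the point
under consideration.

\subsection{Integral formulas}

Regard $W^\pm$ as trace-free symmetric endomorphisms of $\Lambda^\pm$, with
$|W^\pm|^2=\tr (W^\pm)^2$. The Euler characteristic and the signature satisfy:
\begin{equation} \label{gb}
8\pi^2\chi=\|W^+\|^2+\|W^-\|^2+\kappa, \qquad
12\pi^2\tau=\|W^+\|^2-\|W^-\|^2 .
\end{equation}
The Schouten tensor $P=\frac12(\ric-\sigma g)$ has trace $\sigma$, the tensor
$\sigma g-P$ is divergence-free, and $\kappa=2\int(\sigma^2-|P|^2)$. By the
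definition of $Y$, every Lipschitz function $u$ satisfies:
\begin{equation} \label{sobolev}
\int\left(|\nabla u|^2+\sigma u^2\right) \ \geq \ \frac{Y}{6}\,\|u^2\| .
\end{equation}
Since $\int s^2=Y^2$, Aubin's bound $Y\leq8\sqrt6\,\pi$ gives, as in \cite{G2}:
\begin{equation} \label{aubin}
\kappa\ \leq\ Y^2/24\ \leq\ 16\pi^2 .
\end{equation}

\subsection{Quaternionic frames}

We view self-dual 2-forms as skew endomorphisms of $TM$, and rescale the
metric of $\Lambda^+$ so that orthogonal complex structures have length one.
We only use orthonormal frames $J_1,J_2,J_3$ with $J_1J_2=J_3$. Whenever
$i,j,k$ occur together, they form a cyclic permutation of $1,2,3$, and
$\sum_k$ runs over the three such triples. For tangent vectors $u,v$:
\begin{equation} \label{quat}
\la J_ku,v\ra=\la J_iu,J_jv\ra .
\end{equation}

Let $\omega=\sum\omega_lJ_l$ be a section of $\Lambda^+$, and write
$\nabla\omega=\sum D_l\otimes J_l$. Then $\omega$ is harmonic if and only if
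it is coclosed, that is, $\sum J_lD_l=0$. The $\Lambda^+$ block of the
curvature operator is $W^++s/12$, so that:
$$ F_k\omega:=\sum_{\mu,\nu}\la J_k\partial_\mu,\partial_\nu\ra\nabla^2_{\mu\nu}\omega
   =-\left[(W^++s/12)J_k\,,\,\omega\right] . $$
In terms of $\rr=2W^++\sigma$, this reads:
\begin{equation} \label{curv}
(F_k\omega)_i=\rr_{kk}\omega_j-\rr_{kj}\omega_k, \qquad
(F_k\omega)_j=-\rr_{kk}\omega_i+\rr_{ki}\omega_k .
\end{equation}

%-------------------------------------------------------------------

\section{Matrix-valued conformal factors} \label{matrix}

Fix $0<r\leq1$, and let $h$ be a smooth map from $M$ to the positive definite
symmetric $N\times N$ matrices. It defines a varying inner product
$$ u\cdot v=u^{\top}h^{-1}v $$
on $\real^N$, and we measure endomorphisms by the associated Hilbert--Schmidt
norm. The endomorphisms $a_\mu=(\nabla_\mu h)h^{-1}$ are self-adjoint, and:
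\begin{equation} \label{leibniz}
\nabla(u\cdot v)=\nabla u\cdot v+u\cdot\nabla v-u\cdot av .
\end{equation}
Put
$$ a^2=\sum_\mu a_\mu a_\mu, \qquad K=\sum_{\mu<\nu}|[a_\mu,a_\nu]|^2, \qquad
   \sigma_h=\sigma-r\dv a-r^2a^2 . $$
When $N=1$, the metric $h^{2r}g$ has scalar curvature $6h^{-2r}\sigma_h$. Our
first aim is to bound $\|\sigma_h\|$ from below for every $h$; the second is
to prescribe $\sigma_h$.

\subsection{A Gauss--Bonnet inequality}

\begin{prop} \label{mgb}
For every $h$,
$$ \frac32\,\|\sigma_h\|^2\ \geq\ N\kappa+(r^2+r^4)\int K . $$
\end{prop}

\pf We imitate the proof that $\kappa$ is conformally invariant. Since
$\nabla_\mu a_\nu-\nabla_\nu a_\mu=[a_\mu,a_\nu]$, the metric connection
$\hat\nabla=\nabla-\frac12a$ on $\real^N$ has curvature
$-\frac14[a_\mu,a_\nu]$, and
$$ H_{\mu\nu}=\hat\nabla_\mu a_\nu=\nabla_\mu a_\nu-\tfrac12[a_\mu,a_\nu] $$
is symmetric in $\mu,\nu$. Define
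$$ S_{\mu\nu}=\tfrac12\left(a_\mu a_\nu+a_\nu a_\mu-a^2g_{\mu\nu}\right), \qquad
   P_h=P-rH+r^2S . $$
The components of $P_h$ are self-adjoint, and
$\sum_\mu(P_h)_{\mu\mu}=\sigma_h$. Hence the symmetric bilinear form
$$ \Phi(A,B)=\sum_{\mu,\nu}\tr\left(A_{\mu\mu}B_{\nu\nu}-A_{\mu\nu}B_{\mu\nu}\right) $$
satisfies $\Phi(P_h,P_h)\leq\frac34|\sigma_h|^2$.

Write $\ric(a,a)=\sum\ric_{\mu\nu}\tr(a_\mu a_\nu)$. Direct expansion gives:
\begin{align*}
\Phi(P,P)&=N(\sigma^2-|P|^2), &
\Phi(P,H)&=\textstyle\sum(\sigma g-P)_{\mu\nu}\nabla_\mu\tr a_\nu, \\
\Phi(P,S)&=-\tfrac12\ric(a,a), &
\Phi(H,S)&=-\tfrac12\textstyle\sum\nabla_\mu\tr(a_\mu a^2), \\
\Phi(S,S)&=\tfrac12K .
\end{align*}
The two expressions on the right integrate to zero. Finally, integration by
parts and the symmetry of $H$ give:
\begin{align*}
\int\Phi(H,H)&=\int\sum\tr\left(a_\nu(\hat\nabla_\mu\hat\nabla_\nu-\hat\nabla_\nu\hat\nabla_\mu)a_\mu\right)\\
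&=\int\left(\ric(a,a)-\tfrac14\sum\tr\,[a_\mu,a_\nu]^2\right)
 =\int\left(\ric(a,a)+\tfrac12K\right).
\end{align*}
The Ricci terms cancel, leaving
$2\int\Phi(P_h,P_h)=N\kappa+(r^2+r^4)\int K$. \pfend

\subsection{Prescribing the scalar curvature}

\begin{thm} \label{exist}
Let $\cg$ be a smooth map from $M$ to the positive semi-definite symmetric
$N\times N$ matrices, with $\int\cg$ positive definite. Then there is a smooth
positive definite $h$ such that $\sigma_h=\cg h^{-1}$.
\end{thm}

For $r=1$ this is the linear equation $(-\Delta+\sigma)h=\cg$. It is modelled
on the ADHM--Nahm construction, in which the Gram matrix of the Dirac zero
modes is a multiple of the Laplacian of a positive matrix \cite{CG}. We shall
need $r<1$.

The equation is the case $\theta=1-r$ of the family
\begin{equation} \label{family}
\left(-\Delta+\frac{\sigma}{r}\right)h+\theta\sum_\mu\nabla_\mu h\,h^{-1}\nabla_\mu h=\frac{\cg}{r},
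\qquad 0\leq\theta\leq1-r,
\end{equation}
which can also be written as:
\begin{equation} \label{family2}
\dv a+(1-\theta)a^2=(\sigma-\cg h^{-1})/r .
\end{equation}
Every solution satisfies:
\begin{equation} \label{inverse}
\Delta h^{-1}=h^{-1}(a^2-\dv a)=(2-\theta)h^{-1}a^2+(h^{-1}\cg h^{-1}-\sigma h^{-1})/r .
\end{equation}
We first bound $h$ from both sides, then bound its gradient, and then apply
degree theory. Below, $C$ denotes constants depending only on $g$, $\cg$ and $r$.

\begin{lem} \label{c0}
Positive definite solutions of (\ref{family}) satisfy $C^{-1}\leq h\leq C$.
\end{lem}

\pf The maximum principle bounds $\tr h$ from above. Integrating the trace of
(\ref{family2}), and using $1-\theta\geq r$, we get:
\begin{equation} \label{energy}
\int|a|^2+\int\tr(\cg h^{-1})\leq C .
\end{equation}
Consider the pseudo-distance
$$ \delta(x,y)=\max_{u\neq0}\left|\log\frac{u^\top h(x)u}{u^\top h(y)u}\right| . $$
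It is at most the integral of $|a|$ along any path from $x$ to $y$.
Integrating along segments in finitely many convex charts, as in the usual
proof of the Poincar\'e inequality, we obtain $\iint\delta\leq C\int|a|\leq C$.
So there is a point $y$ with $\int\delta(\cdot,y)\leq C$.

By Chebyshev's inequality there is a uniform constant $C'$ such that the set
$A=\{\delta(\cdot,y)\leq C'\}$ satisfies $\int_A\cg\geq\frac12\int_M\cg$. On $A$
we have $h^{-1}\geq\exp(-C')h(y)^{-1}$, so (\ref{energy}) implies
$\tr h(y)^{-1}\leq C$. The function $\phi=\log\tr h^{-1}$ satisfies
$\phi\leq\phi(y)+\delta(\cdot,y)$, and therefore $\int\phi\leq C$.

Now $|\nabla\tr h^{-1}|^2\leq\tr h^{-1}\,\tr(h^{-1}a^2)$ by Cauchy--Schwarz, so
(\ref{inverse}) gives $\Delta\phi\geq-\sigma/r$. Green's formula then shows
that $\sup\phi\leq C$. \pfend

\begin{lem} \label{c1}
Positive definite solutions of (\ref{family}) are uniformly bounded in $C^1$.
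\end{lem}

\pf Otherwise, rescale a sequence of solutions around the points where their
gradients are largest. By lemma \ref{c0} and elliptic estimates, a subsequence
converges in $C^1_{\rm loc}$ to a smooth non-constant solution of
$\Delta h=\theta\sum\nabla_\mu h\,h^{-1}\nabla_\mu h$ on $\real^4$, with
$C^{-1}\leq h\leq C$. We exclude it by a Liouville argument of the kind used
for harmonic maps (compare \cite{HJW}).

For each $u\in\real^N$, the functions $u^\top hu$ and $u^\top h^{-1}u$ are
bounded and subharmonic. The averages of such a function over large balls
tend to its supremum, because their limit does not depend on the centre. So
the averages of $h$ tend to a constant matrix $\bar h$, and $h\leq\bar h$
everywhere. Since $\bar h-h\geq0$, the averages of its norm tend to zero. It
follows that the averages of $h^{-1}$ tend to $\bar h^{-1}$, whence
$h^{-1}\leq\bar h^{-1}$. Thus $h=\bar h$, a contradiction. \pfend

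\paragraph{Proof of theorem \ref{exist}.}
Let $\cal U$ be the open set of symmetric $C^1$ maps with $h>(2C)^{-1}$ and
$\|h\|_{C^1}<2C$, where $C$ is as in the two lemmas. The maps
$$ h\mapsto\left(-\Delta+\frac{\sigma}{r}\right)^{-1}
   \left(\frac{\cg}{r}-\theta\sum\nabla_\mu h\,h^{-1}\nabla_\mu h\right) $$
form a compact homotopy from $\overline{\cal U}$ to $C^1$. Their fixed points
are smooth solutions of (\ref{family}), so none lies on $\partial\cal U$. For
$\theta=0$ the map is constant. Its value is positive definite, since the
Green's function is positive, and so lies in $\cal U$. The Leray--Schauder
degree is therefore one, and there is a fixed point for $\theta=1-r$. \pfend

%-------------------------------------------------------------------

\section{Bochner identities for weighted\\ harmonic forms} \label{bochner}

Let $N=b_+\geq1$. We assemble a basis of the self-dual harmonic forms into one
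$\real^N$-valued form $\omega=\sum\omega_lJ_l$, and apply theorem \ref{exist} to
$\cg=\sum\omega_l\omega_l^\top$. With the resulting inner product on
$\real^N$, define a symmetric endomorphism of $\Lambda^+$ and its trace by:
$$ \Omega_{ln}=\omega_l\cdot\omega_n, \qquad p=\tr\Omega . $$
Since $\sigma_hu=\sum(\omega_l\cdot u)\,\omega_l$, we have:
\begin{equation} \label{norms}
|\sigma_h|^2=\sum\sigma_h\omega_l\cdot\omega_l=|\Omega|^2 .
\end{equation}
By unique continuation, $p>0$ almost everywhere.

\paragraph{Pointwise notation.}
We compute at a point where $p>0$, in a frame $J_l$ which is parallel at that
point and diagonalises $\Omega$ there. Let $m_l$ be the eigenvalues of
$\Omega$, and put:
$$ x_l=m_l/p, \qquad e=x_1x_2+x_2x_3+x_3x_1, \qquad f=x_1x_2x_3 . $$
Then $|x|^2=1-2e$, $0\leq e\leq\frac13$ and $0\leq f\leq e^2/3$.

Both $D_l$ and $B_l=a\omega_l$ belong to $TM\otimes\real^N$, and so do:
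$$ d_l=J_lD_l, \quad \alpha_l=J_lB_l, \quad Z=\sum\alpha_l, \quad
   \beta_l=\alpha_l-\tfrac13Z, \quad T_l=d_l-\tfrac32\beta_l . $$
Each of the triples $d$, $\beta$, $T$ has sum zero; for $d$ this is the
harmonicity of $\omega$. Norms and inner products of triples are summed over
$l$. Setting $\Gamma_k=-2\la\alpha_i,\alpha_j\ra$ and $\Gamma=\sum\Gamma_k$, we have:
\begin{equation} \label{ab}
|\alpha|^2=\Gamma+|Z|^2, \qquad |\beta|^2=\Gamma+\tfrac23|Z|^2 .
\end{equation}
The quantities $\Gamma_k$ will enter with an unfavourable sign. They are
controlled by the commutator term of proposition \ref{mgb}:

\begin{lem} \label{comm}
For any real numbers $\ell_k$, we have $\sum\ell_k\Gamma_k\leq p\sqrt{2\Lambda K}$,
where $\Lambda=\sum_k\ell_k^2x_ix_j$.
\end{lem}

\pf By (\ref{quat}), $\Gamma_k=-2\,\omega_i\cdot C_k\omega_j$, with
$C_k=\sum\la J_k\partial_\mu,\partial_\nu\ra a_\mu a_\nu$. In suitable
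coordinates the $C_k$ are
$$ [a_1,a_2]+[a_3,a_4], \qquad [a_1,a_3]+[a_4,a_2], \qquad [a_1,a_4]+[a_2,a_3] . $$
The cross terms in $\sum|C_k|^2$ cancel, by the invariance of the trace and the
Jacobi identity, so $\sum|C_k|^2=K$. As $C_k$ is skew-adjoint and
$\omega_i\cdot\omega_j=0$, we get $|\Gamma_k|\leq\sqrt{2m_im_j}\,|C_k|$. Now
apply Cauchy--Schwarz. \pfend

\subsection{Divergence formulas}

Consider the vectors
$$ U_{ln}=B_l\cdot\omega_n=U_{nl}, \qquad V_{ln}=D_l\cdot\omega_n, \qquad
   v_k=V_{ij}-V_{ji} , $$
and put $y_k=J_kv_k$ and $z_k=J_k(Z\cdot\omega_k)$. By (\ref{leibniz}),
$\nabla\Omega_{ln}=V_{ln}+V_{nl}-U_{nl}$. Using also the definition of
$\sigma_h$ and (\ref{norms}), we find:
\begin{equation} \label{divu}
\dv\tr U=2\la d,\alpha\ra-(1+r)|\alpha|^2+(\sigma p-|\Omega|^2)/r .
\end{equation}

A symmetric endomorphism $\Xi$ of $\Lambda^+$ determines a vector field
$$ X_\Xi=\sum_{k,l}\Xi_{kl}J_lv_k , $$
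which does not depend on the frame. The choice $\Xi=1$ gives the weighted
Weitzenb\"ock formula. The choice $\Xi=\Omega/p$ gives a second identity,
which is trivial when $N=1$. For triples $u,u'$ write:
$$ (u,u')_x=\sum_kx_k\left(\la u_i,u'_j\ra+\la u_j,u'_i\ra\right) . $$

\begin{lem} \label{divx}
Where $p>0$,
\begin{align*}
-\dv X_1&=2\sigma p-2\la W^+,\Omega\ra+|d|^2-\la d,\alpha\ra, \\
-\dv X_{\Omega/p}&=2e\sigma p-2p\sum_kW^+_{kk}\,x_ix_j+G_1+G_2,
\end{align*}
with
$$ G_1=(d,\alpha-d)_x, \qquad
   G_2=\frac1p\sum_k\la y_i+y_j-z_k+x_k\nabla p\,,\,y_k\ra . $$
\end{lem}

\pf For a vector field $v$ we have
$-\dv(J_kv)=\sum\la J_k\partial_\mu,\partial_\nu\ra\nabla_\mu v_\nu$ at our
point. By (\ref{leibniz}),
$$ -\dv(J_kV_{ln})=(F_k\omega)_l\cdot\omega_n+\la J_k(D_n-B_n),D_l\ra . $$
Together with (\ref{quat}) and (\ref{curv}), this gives:
$$ -\dv(J_kv_k)=\rr_{kk}(m_i+m_j)+\la d_i,\alpha_j-d_j\ra+\la d_j,\alpha_i-d_i\ra . $$
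If $\Xi$ is diagonal at our point, then:
\begin{equation} \label{general}
-\dv X_\Xi=-\sum_k\Xi_{kk}\dv(J_kv_k)+\sum_{k,l}\la J_kJ_l\nabla\Xi_{kl},y_k\ra .
\end{equation}
The first formula follows, since $\sum d_l=0$ and $\tr W^+=0$.

Now let $\Xi=\Omega/p$. As $x_k(x_i+x_j)=e-x_ix_j$, the first sum in
(\ref{general}) accounts for every term of the second formula except $G_2$.
Next, $\sum_lJ_lV_{lk}=0$ and $\sum_lJ_lU_{lk}=Z\cdot\omega_k$, so that
$$ \sum_lJ_l\nabla\Omega_{kl}=\sum_lJ_l(V_{kl}-V_{lk})-Z\cdot\omega_k
   =J_iv_j-J_jv_i-Z\cdot\omega_k . $$
Applying $J_k$, we obtain:
\begin{equation} \label{domega}
\sum_lJ_kJ_l\nabla\Omega_{kl}=y_i+y_j-z_k .
\end{equation}
Since $p\nabla\Xi=\nabla\Omega-\Xi\,\nabla p$, the second sum in (\ref{general})
equals $G_2$. \pfend

For $\eps\geq0$, let $\Omega_\eps$ be the trace-free part of
$\Omega+\eps\,{\rm adj}(\Omega)/p$, the endomorphism with eigenvalues
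$p(x_k+\eps x_ix_j)$. Then:
\begin{equation} \label{oeps}
\tfrac32|\Omega_\eps|^2=p^2\left(1-3e-\eps(e-9f)+\eps^2(e^2-3f)\right).
\end{equation}

\begin{prop} \label{identity}
We have
$$ 2\int\la W^+,\Omega_\eps\ra=
   \int\left(\frac{|\Omega|^2}{r}+\Big(2-\frac1r+2\eps e\Big)\sigma p+\cq\right), $$
where
$$ \cq=|T|^2+\left(r-\tfrac12\right)|Z|^2-\left(\tfrac54-r\right)\Gamma+\eps(G_1+G_2) . $$
\end{prop}

\pf The field $X_{\Omega/p}$, extended by zero to $\{p=0\}$, is Lipschitz,
because the $v_k$ are smooth and $O(\sqrt p)$, while
$\nabla(\Omega/p)=O(1/\sqrt p)$. So the divergence of
$X_1+\eps X_{\Omega/p}+\tr U$ integrates to zero. It is given by lemma
\ref{divx} and (\ref{divu}). Finally,
$|T|^2=|d|^2-3\la d,\alpha\ra+\frac94|\beta|^2$, so (\ref{ab}) shows that
$$ |d|^2-3\la d,\alpha\ra+(1+r)|\alpha|^2
   =|T|^2+\left(r-\tfrac12\right)|Z|^2-\left(\tfrac54-r\right)\Gamma . $$
\pfend

\noindent{\bf Remark:} Completing the square $|T|^2$ plays the part that the
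refined Kato inequality \cite{S} plays for a single form in \cite{G1,G3}.

\subsection{Estimating the gradient terms}

\begin{lem} \label{grad}
Let $x^0=x-\frac13(1,1,1)$, so that $|x^0|^2=\frac23-2e$. Then:
\begin{align}
|\nabla p|&\leq\sqrt p\,\big(|Z|+\sqrt{8/3}\,|T|\big), \label{gradp} \\
G_2&\geq-\tfrac14\left(|Z|+4|T|\right)^2, \label{g2} \\
G_1&\geq\tfrac34\sum x_k\Gamma_k+\tfrac16|Z|^2-|x^0||Z||\beta|
      -\tfrac13|Z||T|-2|x||T||\beta|-|T|^2 . \label{g1}
\end{align}
\end{lem}

\pf From the definitions, $y_k=-J_j(d_i\cdot\omega_j)-J_i(d_j\cdot\omega_i)$.
The same expression with $\alpha$ in place of $d$ vanishes, because $U$ is
symmetric. Substituting $d_l=\frac32\alpha_l-\frac12Z+T_l$, we get:
$$ y_k=\tfrac12(z_i+z_j)+t_k, \qquad
   t_k=-J_j(T_i\cdot\omega_j)-J_i(T_j\cdot\omega_i) . $$
Put $z=\sum z_k$ and $t=\sum t_k=\sum_lJ_l(T_l\cdot\omega_l)$. Summing
(\ref{domega}) over $k$ gives $-\nabla p=2\sum y_k-z$, that is:
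$$ \nabla p=-z-2t . $$
The $\omega_l$ are orthogonal, with squared lengths $m_l$. The inequalities of
Cauchy--Schwarz and Bessel therefore give:
$$ |z|^2\leq p|Z|^2, \qquad \sum|t_k|^2\leq p|T|^2, \qquad |t|^2\leq\tfrac23p|T|^2 . $$
For the last one we used that
$|T_l\cdot\omega_l|^2\leq\frac23\sum_n|T_n\cdot\omega_l|^2$, which holds since
$\sum T_n=0$. This proves (\ref{gradp}).

The same formulas show that $y_i+y_j-z_k+x_k\nabla p=y_k-u_k$, where
$$ u_k=x_kz+2t_k+(2x_k-1)t . $$
Thus $pG_2=|y|^2-\la u,y\ra\geq-\frac14|u|^2$. As $|x|\leq1$ and
$\sum(2x_k-1)^2\leq3$, we have $|u|\leq\sqrt p\,(|Z|+4|T|)$, and (\ref{g2})
follows.

For (\ref{g1}), identify $Z$ with the triple $(Z,Z,Z)$. Then
$d=\frac32\beta+T$ and $\alpha-d=\frac13Z-\frac12\beta-T$, while
$$ \sum x_k\Gamma_k=-(\alpha,\alpha)_x
   =-(\beta,\beta)_x-\tfrac23(\beta,Z)_x-\tfrac29|Z|^2 . $$
Hence:
$$ G_1=\tfrac34\sum x_k\Gamma_k+\tfrac16|Z|^2+(\beta+\tfrac13T,Z)_x-2(T,\beta)_x-(T,T)_x . $$
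If the triples $w,w'$ have sum zero, then
$$ (w,Z)_x=-\sum x^0_k\la w_k,Z\ra, \qquad
   (w,w')_x=-\tfrac13\la w,w'\ra+2\sum x^0_k\la w_k,w'_k\ra . $$
The first is at most $|x^0||w||Z|$ in absolute value. The compression of
${\rm diag}(x^0)$ to the plane of sum zero has eigenvalues $\pm|x^0|/\sqrt6$,
and $\frac13+\sqrt{2/3}\,|x^0|\leq(\frac13+|x^0|^2)^{1/2}=|x|$. So the second is
at most $|x||w||w'|$ in absolute value. Since $|x^0|\leq|x|\leq1$, we obtain
(\ref{g1}). \pfend

%-------------------------------------------------------------------

\section{The Weyl energy} \label{weyl}

Propositions \ref{mgb} and \ref{identity} reduce a lower bound for $\|W^+\|$ to
an inequality between polynomials in $x$.

\begin{lem} \label{reduce}
Suppose that $\cq\geq\cq_0-\sum\ell_k\Gamma_k$, where $\cq_0\geq0$ and the
$\ell_k$ are functions of $x$. Let $\Lambda=\sum_k\ell_k^2x_ix_j$, and let
$\gamma>0$ be a constant such that
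$$ \Psi:=(1-\gamma)(1-2e)+e+\eps(e-9f)-\eps^2(e^2-3f)-\frac{3\Lambda}{\gamma(1+r^2)}\ \geq\ 0 $$
for all $x$. Then:
$$ \|W^+\|^2\ \geq\ \frac{\gamma}{4r^2}N\kappa
   +\frac{3}{4r}\int\left(\cq_0+\Big(2-\frac1r\Big)\sigma p\right). $$
\end{lem}

\pf Put $\lambda=3/(4r)$ and $c=\gamma/(4r^2)$. We integrate the inequality
$|W^+|^2\geq2\lambda\la W^+,\Omega_\eps\ra-\lambda^2|\Omega_\eps|^2$, apply
proposition \ref{identity}, and drop the non-negative term $2\eps e\sigma p$.
By lemma \ref{comm},
$$ \lambda\sum\ell_k\Gamma_k\leq c(r^2+r^4)K+\frac{\lambda^2\Lambda p^2}{2c(r^2+r^4)} . $$
By proposition \ref{mgb} and (\ref{norms}),
$(r^2+r^4)\int K\leq\frac32\|\Omega\|^2-N\kappa$. This gives the stated
inequality, with the integral of
$$ \Big(\frac{\lambda}{r}-\frac{3c}{2}\Big)|\Omega|^2-\lambda^2|\Omega_\eps|^2
   -\frac{\lambda^2\Lambda p^2}{2c(r^2+r^4)} $$
added to its right hand side. By (\ref{oeps}) and $|\Omega|^2=p^2(1-2e)$, this
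expression equals $3p^2\Psi/(8r^2)\geq0$. \pfend

We apply the lemma twice. The first estimate uses only $X_1$ and $\tr U$, and
spends the spare gradient terms on the Sobolev inequality.

\begin{prop} \label{small}
If $\kappa>0$, then
$\|W^+\|^2\geq\left(\frac{36}{49}N+\frac{18}{77}\sqrt N\right)\kappa$.
\end{prop}

\pf Take $r=\frac7{12}$ and $\eps=0$, so that
$\cq=|T|^2+\frac1{12}|Z|^2-\frac23\Gamma$. By (\ref{gradp}) and Cauchy--Schwarz,
$$ |\nabla p|^2\leq\tfrac{44}{3}\,p\left(|T|^2+\tfrac1{12}|Z|^2\right). $$
We may therefore take $\cq_0=\frac3{11}|\nabla\sqrt p|^2$ and $\ell_k=\frac23$.
With $\gamma=1$ we get $\Psi=e-\frac{192}{193}e\geq0$. Since
$2-\frac1r=\frac27>\frac3{11}$, lemma \ref{reduce} and (\ref{sobolev}) give:
$$ \|W^+\|^2\geq\frac{36}{49}N\kappa+\frac{27}{77}\cdot\frac Y6\,\|p\| . $$
Now $Y/6\geq\sqrt{2\kappa/3}$ by (\ref{aubin}), and
$\|p\|\geq\|\Omega\|\geq\sqrt{2N\kappa/3}$ by proposition \ref{mgb}. \pfend

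The slope $\frac{36}{49}$ is less than $\frac34$, so this does not suffice for
large $N$. The field $X_{\Omega/p}$ takes us past $\frac34$.

\begin{prop} \label{large}
$\|W^+\|^2\geq0.752\,N\kappa$.
\end{prop}

\pf Take $r=\frac{23}{40}$ and $\eps=\frac1{20}$. By (\ref{g2}) and (\ref{g1}),
\begin{align*}
\cq+\sum_k\left(\tfrac{27}{40}-\tfrac3{80}x_k\right)\Gamma_k\ \geq\ {}
&\tfrac34|T|^2+\tfrac{17}{240}|Z|^2-\tfrac7{60}|Z||T| \\
&-\tfrac1{10}|x||T||\beta|-\tfrac1{20}|x^0||Z||\beta| .
\end{align*}
We estimate the three products as follows:
\begin{align*}
\tfrac7{60}|Z||T|&\leq\tfrac14|T|^2+\tfrac{49}{3600}|Z|^2, \\
\tfrac1{10}|x||T||\beta|&\leq\tfrac12|T|^2+\tfrac1{200}|x|^2|\beta|^2, \\
\tfrac1{20}|x^0||Z||\beta|&\leq\tfrac1{24}|Z|^2+\tfrac3{200}|x^0|^2|\beta|^2 .
\end{align*}
The right hand side above is then at least $\frac7{450}|Z|^2-\eta|\beta|^2$,
with $\eta=0.015-0.04e$. Since $\frac23\eta\leq\frac1{100}<\frac7{450}$, this is
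at least $-\eta\Gamma$, by (\ref{ab}). So we may take $\cq_0=0$ and
$$ \ell_k=L-\tfrac3{80}x_k, \qquad L=0.69-0.04e . $$
For $0\leq e\leq\frac13$ we have $L\geq0.676$ and $L^2\leq0.4761-0.054e$. Hence:
$$ \Lambda=L^2e-\left(\tfrac9{40}L-\tfrac9{6400}\right)f
   \ \leq\ 0.4761e-0.054e^2-0.15f . $$

Choose $\gamma=4r^2\cdot0.752=0.99452$. Then $3/(\gamma(1+r^2))<2.268$, so:
\begin{align*}
\Psi\ \geq\ {}&0.00548(1-2e)+1.05e-0.0025e^2-0.4425f \\
 &-2.268\,(0.4761e-0.054e^2-0.15f) \\
 \geq\ {}&0.00548-0.0408e+0.1199e^2-0.1023f \\
 \geq\ {}&0.0054-0.041e+0.085e^2 ,
\end{align*}
where the last step uses $f\leq e^2/3$. The final quadratic has discriminant
$0.001681-0.001836<0$, so $\Psi>0$. As $2-\frac1r>0$, lemma \ref{reduce}
gives the result. \pfend

\paragraph{Proof of theorem \ref{weylthm}.}
Since $s>0$ and $b_+>0$, the Weitzenb\"ock formula
$\nabla^*\nabla\omega=2W^+\omega-\frac s3\omega$ shows that $W^+\not\equiv0$.
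This settles the case $\kappa\leq0$, so let $\kappa>0$. The difference
$$ \frac{36}{49}N+\frac{18}{77}\sqrt N-\frac{3N+1}{4}
   =\frac{18}{77}\sqrt N-\frac{3N}{196}-\frac14 $$
is a concave function of $N$. It exceeds $0.04$ at $N=2$ and equals
$\frac1{44}$ at $N=196$. Thus proposition \ref{small} proves the theorem for
$2\leq N\leq196$. For $N>125$ we have $0.752N>(3N+1)/4$, and proposition
\ref{large} applies. \pfend

%-------------------------------------------------------------------

\section{Proof of the classification} \label{class}

Besides theorem \ref{weylthm}, we need the following known results. They are
stated in our normalisation, for $M$ oriented with $Y>0$ and $\kappa>0$; here
$\|W\|^2=\|W^+\|^2+\|W^-\|^2$.
\begin{enumerate}
\item The conformal class contains a metric of positive Ricci curvature \cite{CGY1}.
\item If $b_+\geq1$, then $\|W^+\|^2\geq\frac{4\pi^2}{3}(2\chi+3\tau)$ \cite{G1}.
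By (\ref{gb}), this is equivalent to $\|W^+\|^2\geq\kappa$.
\item If $\|W\|^2<\kappa$, then $M$ is diffeomorphic to $S^4$ \cite{CGY2}.
\item If $b_+,b_-\geq1$ and $\|W\|^2=2\kappa$, then $(M,g)$ is conformal to the
standard $S^2\times S^2$ \cite[Theorem C]{CGZ}.
\item If $g$ is Einstein and $W^+\not\equiv0$, then $\|W^+\|^2\geq\kappa$
\cite{G3,GL}. If $g$ is Einstein and $W^+\equiv0$, then, up to scale and
orientation, $(M,g)$ is the round $S^4$ or the Fubini--Study $\cp$ (Hitchin;
see \cite[13.30]{B}).
\end{enumerate}

\paragraph{Proof of theorem \ref{mainthm}.}
Applying (1) to an oriented cover shows that $\pi_1(M)$ is finite. The
universal cover has positive Yamabe constant and total $Q$-curvature
$|\pi_1(M)|\,\kappa$, which is at most $16\pi^2$ by (\ref{aubin}). Hence $M$ is
simply connected. Orient it so that $b_+\leq b_-$. Then $\chi=2+2b_++|\tau|$,
and (\ref{gb}) becomes:
\begin{equation} \label{top}
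\|W^+\|^2=8\pi^2(b_++1)-2\pi^2|\tau|-\tfrac12\kappa .
\end{equation}

Suppose first that $b_+\geq1$. By (2) and theorem \ref{weylthm},
$\|W^+\|^2\geq\frac14(3b_++1)\kappa$, with strict inequality if $b_+\geq2$. So
(\ref{top}) gives
$$ \kappa\ \leq\ \frac{32\pi^2}{3}-\frac{8\pi^2|\tau|}{3(b_++1)} , $$
again strictly if $b_+\geq2$. The hypothesis now forces $b_+=b_-=1$ and
$\kappa=32\pi^2/3$. Then $\|W\|^2=32\pi^2-\kappa=2\kappa$, and (4) shows that
$(M,g)$ is conformal to the standard $S^2\times S^2$. If $g$ is Einstein, it is
homothetic to the product metric, by Obata's theorem that a non-round
conformal class contains at most one Einstein metric up to scale \cite{Ob}.

Suppose next that $b_+=0$. Then (\ref{top}) gives
$\|W^+\|^2\leq\frac83\pi^2-2\pi^2|\tau|$, so $b_2=|\tau|\leq1$. If $b_2=1$, then
$M$ is homeomorphic to $\cp$ by Freedman's theorem \cite{F}. If $b_2=0$, then
$\|W\|^2=16\pi^2-\kappa<\kappa$, and $M$ is diffeomorphic to $S^4$ by (3). In
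both cases $\|W^+\|^2<\kappa$, so (5) identifies $g$ when it is Einstein.

Finally, if $\ric=3g$, then $\vol(M)\geq\frac23\vol(S^4)$ is the same as
$\kappa\geq32\pi^2/3$. This proves the last assertion. \pfend

%-------------------------------------------------------------------

\section{Conclusion}

Two points are not settled by our argument. First, for metrics that are not
Einstein, the second case of theorem \ref{mainthm} identifies $M$ only up to
homeomorphism. The smooth type in this range is the subject of a conjecture
in \cite{CGZ}.

Second, we do not claim that the coefficient in theorem \ref{weylthm} is
optimal for $b_+\geq2$. If $(3b_++1)/4$ could be replaced by $b_+$, then
(\ref{gb}) would give
$$ \vol(M)\ \leq\ \frac{b_2+2}{2b_2+2}\,\vol(S^4) $$
for every oriented four-manifold with $\ric=3g$. The three spaces in theorem
\ref{mainthm} attain this bound for $b_2=0,1,2$.

\begin{thebibliography}{99}

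\bibitem{AES} K. Akutagawa, H. Endo, H. Seshadri, A gap theorem for positive
Einstein metrics on the four-sphere. arXiv:1801.10305.

\bibitem{B} A. L. Besse, {\em Einstein manifolds}. Springer (1987).

\bibitem{CGY1} S.-Y. A. Chang, M. J. Gursky, P. C. Yang, An equation of
Monge--Amp\`ere type in conformal geometry, and four-manifolds of positive
Ricci curvature. Ann. of Math. {\bf 155} (2002), 709--787.

\bibitem{CGY2} S.-Y. A. Chang, M. J. Gursky, P. C. Yang, A conformally
invariant sphere theorem in four dimensions. Publ. Math. IH\'ES {\bf 98}
(2003), 105--143.

\bibitem{CGZ} S.-Y. A. Chang, M. J. Gursky, S. Zhang, A conformally invariant
gap theorem characterizing $\cp$ via the Ricci flow. arXiv:1809.05918.

\bibitem{CG} E. Corrigan, P. Goddard, Construction of instanton and monopole
solutions and reciprocity. Ann. Physics {\bf 154} (1984), 253--279.

\bibitem{F} M. H. Freedman, The topology of four-dimensional manifolds.
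J. Differential Geom. {\bf 17} (1982), 357--453.

\bibitem{G1} M. J. Gursky, The Weyl functional, de Rham cohomology, and
K\"ahler--Einstein metrics. Ann. of Math. {\bf 148} (1998), 315--337.

\bibitem{G2} M. J. Gursky, The principal eigenvalue of a conformally invariant
differential operator, with an application to semilinear elliptic PDE.
Comm. Math. Phys. {\bf 207} (1999), 131--143.

\bibitem{G3} M. J. Gursky, Four-manifolds with $\delta W^+=0$ and Einstein
constants of the sphere. Math. Ann. {\bf 318} (2000), 417--431.

\bibitem{GKS} M. J. Gursky, C. L. Kelleher, J. Streets, Index-energy estimates
for Yang--Mills connections and Einstein metrics. arXiv:1901.04539.

\bibitem{GL} M. J. Gursky, C. LeBrun, On Einstein manifolds of positive
sectional curvature. Ann. Global Anal. Geom. {\bf 17} (1999), 315--328.

\bibitem{GM} M. J. Gursky, A. Malchiodi, Mass and volume of four-dimensional
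Einstein metrics. arXiv:2512.07257.

\bibitem{HJW} S. Hildebrandt, J. Jost, K.-O. Widman, Harmonic mappings and
minimal submanifolds. Invent. Math. {\bf 62} (1980), 269--298.

\bibitem{HM} S. Honda, A. Mondino, Gap phenomena under curvature restrictions.
arXiv:2410.04985.

\bibitem{LP} J. M. Lee, T. H. Parker, The Yamabe problem. Bull. Amer. Math.
Soc. {\bf 17} (1987), 37--91.

\bibitem{LMZ} C. Li, M. Miao, K. Zhang, The sharp volume gap for K\"ahler
manifolds with positive Ricci curvature. arXiv:2608.08193.

\bibitem{Ob} M. Obata, The conjectures on conformal transformations of
Riemannian manifolds. J. Differential Geom. {\bf 6} (1971), 247--258.

\bibitem{Oz} T. Ozuch, Positive Einstein metrics on infinitely many
four-manifolds. arXiv:2610.08052.

\bibitem{S} W. Seaman, Harmonic two-forms in four dimensions. Proc. Amer.
Math. Soc. {\bf 112} (1991), 545--548.

\end{thebibliography}

\end{document}
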